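\documentclass{amsart}
\usepackage{amssymb, mathrsfs, amsthm, amsmath}

\title[An optimal Bogomolov bound for Drinfeld modules]{An optimal Bogomolov bound for the powers of an arbitrary Drinfeld module}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}_\infty}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ga}{\mathbb{G}_{\mathrm{a}}}
\newcommand{\Sk}{\mathbb{S}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\End}{\operatorname{End}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
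\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\begin{abstract}
Let $\phi$ be a Drinfeld module of generic characteristic over a global function field, of any rank and with any endomorphism ring. We prove that if a proper subvariety $Y\subset\phi^n$ lies in no translate of a proper submodule, then the essential minimum of the canonical height on $Y$ satisfies
\[\mu(Y)\geq c/\omega(Y).\]
Here $\omega(Y)$ is the least degree of a hypersurface containing $Y$, and $c>0$ depends only on $\phi$ and $n$. This is the analogue for Drinfeld modules of the effective Bogomolov conjecture, and the dependence on $\omega(Y)$ is best possible.
\end{abstract}
\maketitle

\section{Introduction}

Let $A$ be the ring of functions regular away from one place on a smooth projective curve over a finite field of characteristic $p$, and let $\Kbar$ be an algebraic closure of its fraction field. Let $\phi$ be a Drinfeld $A$-module of generic characteristic over $\Kbar$. We write $\phi^n$ for $\Ga^n$ with the diagonal action of $A$, and put $\hat h(z)=\sum_i\hat h_\phi(z_i)$, where $\hat h_\phi$ is the canonical height of Denis~\cite{denis}. A \emph{submodule} of $\phi^n$ is a connected algebraic subgroup stable under $A$. Subvarieties are irreducible and defined over $\Kbar$, and a subvariety is \emph{transverse} if it lies in no translate of a proper submodule.

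The \emph{essential minimum} $\mu(Y)$ of a subvariety $Y$ is the infimum of those $\mu$ for which the points of height at most $\mu$ are Zariski dense in $Y$. Our main result bounds it from below in terms of the \emph{obstruction degree} $\omega(Y)$, the least degree of a non-zero polynomial over $\Kbar$ which vanishes on $Y$.

\begin{theorem}\label{th:main}
There is a constant $c>0$, depending only on $\phi$ and $n$, such that every transverse subvariety $Y\subsetneq\phi^n$ satisfies
\[\mu(Y)\geq c/\omega(Y).\]
\end{theorem}

Neither the height of $Y$ nor its field of definition enters the bound. A statement about arbitrary subvarieties follows by projection.

\begin{corollary}\label{cor:degree}
Let $Y\subseteq\phi^n$ be a subvariety, and let $e$ be its codimension in the smallest translate of a submodule containing it. If $e\geq1$, then
\[\mu(Y)\geq c\,(\deg Y)^{-1/e},\]
where $c>0$ depends only on $\phi$ and $n$. In particular, $\mu(Y)=0$ only if $Y$ is a translate of a submodule by a torsion point.
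\end{corollary}

The last assertion is the Bogomolov conjecture for Drinfeld modules, formulated by Ghioca~\cite{ghioca1}. It strengthens the Manin--Mumford theorem of Scanlon~\cite{scanlon}; see \cite{bns} for a recent approach to the latter, and \cite{ghioca2} for modules defined over a finite field. Our concern here is the rate, which cannot be improved.

\begin{proposition}\label{prop:sharp}
Let $Y\subsetneq\phi^n$ be transverse. There are transverse subvarieties $Y_N$ of the same dimension such that $\omega(Y_N)\to\infty$ and $\mu(Y_N)\omega(Y_N)\leq\mu(Y)\omega(Y)$.
\end{proposition}

For tori and abelian varieties, bounds of the shape above were conjectured by Amoroso and David~\cite{ad} and by David and Philippon~\cite{dp}. They were obtained up to logarithmic factors for tori in \cite{ad, av}, and for abelian varieties by Galateau~\cite{galateau} under a hypothesis on ordinary primes. We know of no earlier bound of the right order for a Drinfeld module without complex multiplication. We do not compute the constant $c$, and our results say nothing about Lehmer's problem for individual points.

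Two obstacles are peculiar to this setting. The first is that $\Ga^n$ has many algebraic subgroups which are transverse, and for these the set $Y-Y$ is no larger than $Y$. The second is that the homomorphisms $\phi^n\to\phi$ generally detect only a thin set of the characters of the Julia set at infinity. We deal with both by using linear forms in the \emph{B\"ottcher coordinates} of $\phi^n$. These forms are not algebraic, but they give rise to heights, and we describe enough characters in terms of them by Artin--Schreier equations. The outcome is the following distribution result. Let $G$ be the Green's function of $\phi^n$ at an infinite place. For small $\delta$, the set $\{G<\delta\}$ is a union of about $\delta^{-n}$ polydiscs.

\begin{theorem}\label{th:cells}
There are constants $C_0, c>0$, depending only on $\phi$ and $n$, with the following property. If $Y\subseteq\phi^n$ is a transverse curve and $\delta>C_0\mu(Y)$ is rational, then some Galois conjugate of $Y$ has points in at least $c\delta^{-n}$ connected components of the analytic domain $\{G<\delta\}$.
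\end{theorem}

Section~\ref{sec:prelims} fixes notation. In Section~\ref{sec:forms} we construct the linear forms and their heights; this is where we use Zywina's theorem~\cite{zywina} on the $\infty$-adic Galois representation. Section~\ref{sec:chars} produces the characters and estimates their sums on a curve over the residue field. Theorem~\ref{th:cells} is proved in Section~\ref{sec:curves}, and the other results are deduced from it in Section~\ref{sec:general}.

\section{Notation and preliminaries}\label{sec:prelims}

\subsection{Heights and valuations}
Fix a non-constant $T\in A$ and put $K=\FF_p(T)$. Let $\tau$ be the $p$-power Frobenius, and write
\[\phi_T=a_0+a_1\tau+\cdots+a_r\tau^r,\qquad a_0=T,\quad a_r\neq0.\]
For a place $v$ of $K$ we put $|x|_v=\exp(-\deg(v)\ord_v x)$, and a place $w\mid v$ of a finite extension $K_1$ has weight $n_w=[K_{1,w}:K_v]/[K_1:K]$. Another choice of $T$ multiplies all heights by a constant. The notation $\ll$ involves constants depending only on $\phi$, $T$ and $n$.

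A \emph{valued field} is a complete, algebraically closed, non-archimedean field $\Omega$ with an embedding of $\Kbar$, whose absolute value on $K$ is either trivial or some $|\cdot|_v$. Put $\|x\|=\log^+|x|$. The Green's function of $\phi$ on $\Omega$ is $\lim_N p^{-rN}\|\phi_{T^N}(z)\|$, and $\hat h_\phi$ is the weighted sum of the Green's functions over all places~\cite{poonen}.

We use the skew fields of twisted Laurent series
\[\Sk=\Fbar(\!(\tau^{-1})\!)\supseteq\DD=\FF_{p^r}(\!(\tau^{-1})\!),\]
with the absolute value $|\alpha|=p^{\deg_\tau\alpha}$. The skew field $\DD$ is the centralizer of $\tau^r$ in $\Kbar(\!(\tau^{-1})\!)$, and it has finite dimension over its centre.

\subsection{Submodules}

\begin{lemma}\label{lem:submodules}
The following hold over any algebraically closed field $\Omega\supseteq\Kbar$.
\begin{enumerate}
\item Let $e\geq1$. A subvariety $Y$ is transverse if and only if some map
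\[Y^J\to\Ga^n,\qquad (y_1,\dots,y_J)\mapsto\sum_j\phi_{T^{ee_j}}(y_j)\qquad(e_j\geq0)\]
is dominant.
\item Every submodule is the identity component of the kernel of a matrix with entries in $\End_{\Kbar}(\phi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (2) is standard \cite{thiery}, all endomorphisms being defined over $\Kbar$. In (1) the condition is clearly sufficient. For the converse, fix $y_0\in Y$. The sets $\phi_{T^{ej}}(Y-y_0)$ generate a connected algebraic subgroup $S$, which is a finite sum of such sets and is stable under $\phi_{T^e}$. It is enough to see that $S$ is a submodule.

Connected subgroups correspond to left subspaces of $\Omega(\tau)^n$, and a subgroup is stable under $\phi_a$ exactly when the entries of the reduced echelon basis of its subspace commute with $\phi_a$. In $\Omega(\!(\tau)\!)$ the exponential of $\phi$ conjugates each $\phi_a$ to the scalar $a$, and the centralizer of $T^e$ is $\Omega$. So anything commuting with $\phi_{T^e}$ commutes with every $\phi_a$.
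\end{proof}

\section{Linear forms in the B\"ottcher coordinates}\label{sec:forms}

\subsection{The B\"ottcher coordinate}
The series $B$ in the next lemma goes back to Drinfeld and J.-K.~Yu; see \cite{yu, zywina}. It need not converge, but it can be evaluated modulo integral elements. For a valued field $\Omega$ with valuation ring $\mathcal{O}$, let $\widehat\Omega$ be the completion of the group $\Omega/\mathcal{O}$ for the ultrametric norm $\|\cdot\|$. It is a left $\Sk$-vector space, and $\|\alpha x\|=|\alpha|\,\|x\|$.

\begin{lemma}\label{lem:bottcher}
There is a series $B=\sum_{i\geq0}B_i\tau^{-i}$ over $\Kbar$ with $B_0\neq0$ and $B\phi_T=\tau^rB$. Put $S_I(z)=\sum_{i\leq I}B_iz^{p^{-i}}$. For each valued field there is an additive map $b:\Omega\to\widehat\Omega$, compatible with extensions, such that $b\circ\phi_T=\tau^rb$ and
\begin{equation}\label{eq:approx}
\|B_i\|\leq\kappa,\qquad\|b(z)-S_I(z)\|\leq p^{-I}\|z\|+\kappa,\qquad\big|\,\|b(z)\|-\|z\|\,\big|\leq\kappa
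\end{equation}
for all $i$, $I$ and $z$. Here $\kappa$ depends only on the absolute value induced on $K$. It is zero for the trivial absolute value and for almost all $v$.
\end{lemma}

\begin{proof}
The equation for $B$ says that
\[B_i^{p^r}-a_r^{p^{-i}}B_i=\sum_{j<r}B_{i-r+j}\,a_j^{p^{-(i-r+j)}},\]
and can be solved recursively, with $B_0^{p^r-1}=a_r$. By induction $\|B_i\|\leq\kappa_0=\max_j\|a_j\|$. Hence $\|S_{I'}(z)-S_I(z)\|\leq p^{-I}\|z\|+\kappa_0$ for $I'\geq I$, and
\[\limsup_{I\to\infty}\|S_I(\phi_T(z))-S_I(z)^{p^r}\|\leq p^r\kappa_0.\]
It follows that $b(z)=\lim_N\tau^{-rN}S_{I_N}(\phi_{T^N}(z))$ exists for any sequence $I_N\geq2rN$, and does not depend on the sequence. This map is additive and satisfies the functional equation. Taking all $I_N$ large and telescoping gives the second estimate, with $2\kappa_0$ in place of $\kappa$. That estimate shows that $\|b(z)\|=\|B_0z\|$ once $\|z\|$ exceeds a fixed multiple of $\kappa_0+|\log|B_0||$, and the third estimate follows.
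\end{proof}

In particular $\|b(z)\|$ is the Green's function of $\phi$. If an automorphism $\iota$ of $\Kbar$ fixes the $a_j$, then $\iota(B)=g_\iota B$ for some $g_\iota\in\DD$ with $|g_\iota|=1$, and the map attached to $\iota(B)$ is $g_\iota b$.

A \emph{form} is a vector $\ell=(\alpha_1,\dots,\alpha_n)\in\Sk^n$. We put $|\ell|=\max|\alpha_i|$ and, for $z\in\Omega^n$,
\[\ell(z)=\sum_i\alpha_ib(z_i),\qquad G_\ell(z)=\|\ell(z)\|,\qquad G(z)=\max_i\|b(z_i)\|.\]
Thus $G_\ell\leq|\ell|G$.

\subsection{Degrees on a curve}
Let $Y\subseteq\phi^n$ be a curve. Each point $P$ at infinity on its smooth completion gives an absolute value $\exp(-\ord_P)$ on $\Kbar(Y)$, and so a valued field $\Omega_P$ and a point $z_P\in Y(\Omega_P)$. We define
\[\deg\ell=\sum_PG_\ell(z_P).\]
This is subadditive in $\ell$, is at most a constant times $|\ell|$, and satisfies $\deg(\alpha\ell)=|\alpha|\deg\ell$.

\begin{lemma}\label{lem:positive}
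If $Y$ is transverse, then $\deg\ell>0$ for every form $\ell\neq0$.
\end{lemma}

\begin{proof}
Let $L/K$ be a finite extension over which $\phi_T$ and $Y$ are defined. If $\iota\in\operatorname{Aut}(\Kbar/L)$ acts on $\Fbar$ by $x\mapsto x^{p^d}$ with $d\in\ZZ$, put $\rho_\infty(\iota)=\iota(B^{-1})\tau^dB$. Zywina \cite[Theorem~1.2]{zywina} proved that the image of $\rho_\infty$ contains a subgroup of finite index in the unit group of the centralizer of $\End_{\Kbar}(\phi)$ in $\Kbar(\!(\tau^{-1})\!)$. We apply this to $\phi$ as an $\FF_p[T]$-module, and find $\iota$ and $e\geq1$ with $\rho_\infty(\iota)=\phi_T^{-e}$. Equivalently, $\tau^{-d}g_\iota=\tau^{re}$.

Suppose that $\deg\ell=0$. Since $\iota$ permutes the points at infinity, the form $\iota(\ell)g_\iota=\tau^d\ell\tau^{re}$ also has degree zero. So $\ell\tau^{rej}$ has degree zero for every $j\geq0$. If $\Omega$ is trivially valued on $\Kbar$ and $y\in Y(\Omega)$, then either $y$ is integral, or it induces a power of some $\exp(-\ord_P)$ on $\Kbar(Y)$. In both cases $\ell(\phi_{T^{ej}}(y))=0$ for all $j$.

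Now choose $i$ with $\alpha_i\neq0$, and a valuation of $\Kbar(z_1,\dots,z_n)$, trivial on $\Kbar$, for which $z_i$ is the only non-integral coordinate. Then $\ell(z)\neq0$. By Lemma~\ref{lem:submodules} we can write $z=\sum\phi_{T^{ee_j}}(y_j)$ with $y_j\in Y(\Omega)$, for some valued extension $\Omega$. Additivity gives $\ell(z)=0$, a contradiction.
\end{proof}

\subsection{Heights attached to forms}
Suppose that $Y$ and its smooth completion are defined over $K_1$. For each place $w$ of $K_1$ fix an embedding of $\Kbar$ inducing $w$, and let $Y_w$ be the Berkovich analytification of the normalization of $Y$ over the completion of $\Kbar$. We use the usual potential theory on $Y_w$ \cite{bpr, cl}. In particular, if a function is piecewise affine, then its Laplacian $dd^c$ has at each point a mass equal to the sum of the outgoing slopes. An integral sign always means $\sum_{w\mid\infty}n_w\int_{Y_w}$.

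A \emph{test function} is a family $u=(u_w)_{w\mid\infty}$ of continuous, compactly supported, Galois-invariant functions, each factoring through the retraction to a finite graph on which it is piecewise polynomial. Its energy is $\En(u)=\int|du|^2$. For $y\in Y(\Kbar)$ smooth, $\nu_y$ denotes the family of uniform probability measures on the Galois orbit of $y$ over $K_1$.

\begin{definition}
A function is \emph{admissible} if it has the shape
\[\Gamma=\max\{c\,G,\ c'\log^+|T|,\ c_1G_{\ell_1},\dots,c_JG_{\ell_J}\}\]
with positive rational coefficients. We put $\deg\Gamma=\sum_P\Gamma(z_P)$.
\end{definition}

The next lemma is the variational principle of Szpiro, Ullmo and Zhang~\cite{suz}, in the form it takes on curves \cite{autissier, cl}.

\begin{lemma}\label{lem:hodge}
Let $\Gamma$ be admissible, and let $K_1$ be large enough in terms of $\Gamma$. Then $\Gamma$ does not depend on the embeddings chosen. For $w\mid\infty$ it is proper, piecewise affine and subharmonic on $Y_w$, the measure $dd^c\Gamma$ has mass $\deg\Gamma$, and
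\begin{equation}\label{eq:energy}
\En(\min\{\Gamma,1\})\leq\deg\Gamma.
\end{equation}
Let $h_\Gamma(y)$ be the weighted sum, over all places, of the averages of $\Gamma$ on the Galois orbit of $y$. Suppose that $y$ runs through a sequence of distinct points with $h_\Gamma(y)\leq\epsilon$. Then
\begin{equation}\label{eq:self}
\int\Gamma\,dd^c\Gamma\leq2\epsilon\deg\Gamma,
\end{equation}
and for every real test function $u$,
\begin{equation}\label{eq:equi}
\limsup_y\Big|\deg\Gamma\int u\,d\nu_y-\int u\,dd^c\Gamma\Big|^2\leq2\epsilon\,\En(u)\deg\Gamma.
\end{equation}
\end{lemma}

\begin{proof}
Replace each form $(\alpha_i)$ occurring in $\Gamma$, including the coordinate forms which make up $G$, by
\[\sum_i\alpha_i'\tau^{-rN}S_I(\phi_{T^N}(z_i)),\]
where $\alpha_i'$ is a finite truncation of $\alpha_i$. Call the result $\Gamma_N$. By \eqref{eq:approx} we can fix $I$ and the truncations so that each error, multiplied by its coefficient, has norm at most $\frac12\Gamma+O(p^{-rN}\kappa)$. By the ultrametric inequality, $\Gamma_N=\Gamma$ except where both are $O(p^{-rN}\kappa)$. Thus $\Gamma_N\to\Gamma$ uniformly. Equality holds at almost all places, at the points $z_P$, and, for large $N$, at all $w\mid\infty$, where $\Gamma\geq c'$.

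A $p$-power of each approximating function lies in $K_1[z]$, for a field $K_1$ independent of $N$. So $\Gamma_N$ is a rational multiple of $\log\max\{1,|P_1|,\dots,|P_e|\}$ with $P_j\in K_1[z]$. It defines a nef $\mathbb{Q}$-divisor on a projective model of $Y$, of degree $\deg\Gamma$ on the generic fibre. This proves the first assertions. The flux of $d\Gamma$ through any level set is at most $\deg\Gamma$, and integrating over the levels gives \eqref{eq:energy}.

For the rest we may replace $\Gamma$ by $\Gamma_N$, and $u$ by a model function, and then pass to the limit. By Riemann--Roch on a model, for every rational $\lambda$,
\[\liminf_y\Big(h_\Gamma(y)+\lambda\int u\,d\nu_y\Big)\geq\frac{(\Gamma+\lambda u)^2}{2\deg\Gamma}=\frac{\Gamma^2+2\lambda\int u\,dd^c\Gamma-\lambda^2\En(u)}{2\deg\Gamma}.\]
The self-intersection $\Gamma^2$ is the height of the polar divisor plus the integrals of $\Gamma\,dd^c\Gamma$ at all places. All these terms are non-negative, so $\lambda=0$ gives \eqref{eq:self}. Optimizing over $\lambda$ gives \eqref{eq:equi}.
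\end{proof}

\section{Characters at the infinite place}\label{sec:chars}

\subsection{Artin--Schreier equations}
Fix an embedding of $\Kbar$ in $\CC$, the completed algebraic closure of $K_\infty$, and let $\mm$ be the maximal ideal of its valuation ring. For $\beta\in\mm$ put $s(\beta)=-\log|\beta|$, which is rational if $\beta\neq0$. The rule
\[\beta*\sum_ic_i\tau^i=\sum_i(\beta c_i)^{p^{-i}}\]
makes $\mm$ a right $\Sk$-vector space, and $s(\beta*\alpha)=s(\beta)/|\alpha|$.

Let $\Omega\supseteq\CC$ be a valued field. For $\beta\in\mm$ and $x\in\widehat\Omega$, the product $\beta x$ is well defined modulo the maximal ideal $\mm_\Omega$, and it vanishes when $\|x\|<s(\beta)$. A \emph{perfect polynomial} is a $p$-power root of a polynomial over $\CC$. A function $\Theta:\Omega^n\to\Omega/\mm_\Omega$, given for all such $\Omega$, is \emph{split} if on each bounded polydisc there is a perfect polynomial $W$ with $W^p-W\equiv\Theta$. Split functions form a group, which contains $P^{p^i}-P$ for every perfect polynomial $P$. On a bounded disc, $b$ is a uniform limit of perfect polynomials. So, truncating $\alpha$ and treating one monomial at a time, we see that
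\begin{equation}\label{eq:balanced}
\beta\cdot\alpha b(z)-(\beta*\alpha)\cdot b(z)\quad\text{is split, for all }\beta\in\mm,\ \alpha\in\Sk.
\end{equation}

\begin{proposition}\label{prop:chars}
There exist a finite field $F\supseteq\FF_{p^r}$, an element $h\in\Sk$ with $|h|=1$, and non-zero $\beta_1,\dots,\beta_k\in\mm$ with the following properties. Write $\EE=F(\!(\tau^{-1})\!)$ and $s_j=s(\beta_j)$.
\begin{enumerate}
\item The left $\EE$-span $\mathscr{M}$ of $h\DD$ is finite-dimensional and stable under $\operatorname{Gal}(\Fbar/F)$.
\item If $i\neq j$, then $s_i/s_j\notin p^{\ZZ}$.
\item For each $\delta>0$ there is a finite subgroup $H\subseteq(\mathscr{M}^n)^k$, with $\#H\gg\delta^{-n}$, such that for every $(\ell_1,\dots,\ell_k)\in H$ we have $|\ell_j|\leq s_j/\delta$, and $\sum_j\beta_j\ell_j(z)$ is split.
\end{enumerate}
\end{proposition}

\begin{proof}
We start from the duality between an additive polynomial and its adjoint (compare \cite{poonenadj}). Write $|P|_R$ for the supremum of $|P|$ on the disc $|z|\leq R$. Fix a small radius $R_0$, put $R_1=R_0/|T|$, and take $M$ large. Let $Z_i$ be the part of $\phi[T^M]$ in the disc of radius $R_i$. The exponential identifies $Z_i$ with the set of periods of size at most $|T|^MR_i$. The periods form a discrete $\FF_p[T]$-module of rank $r$, so $\#(Z_0/Z_1)=p^r$. Choose a space of linear maps $\lambda:\phi[T^M]\to\FF_p$ which vanish on $Z_1$, restricting isomorphically onto the dual of $Z_0/Z_1$.

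Each $\lambda$ is the restriction of a unique additive polynomial $W_\lambda$ of degree less than $p^{rM}$. Comparing roots, we get
\[W_\lambda^p-W_\lambda=\beta_\lambda\phi_{T^M}\]
for a constant $\beta_\lambda$, additive in $\lambda$. For $\lambda\neq0$, let $R_\lambda\in(R_1,R_0]$ be the least absolute value of a point at which $\lambda\neq0$. Since $W_\lambda^{-1}(\FF_p)=\phi[T^M]$, this is the radius at which $|W_\lambda|_R$ reaches $1$. Hence $|\beta_\lambda|\,|\phi_{T^M}|_{R_\lambda}=1$.

The map $\gamma\mapsto\gamma*B=\sum(\gamma B_i)^{p^i}$ is an additive bijection between small discs, and multiplies absolute values by $|B_0|$. As $M$ is large, we may define $\gamma_\lambda$ by $\gamma_\lambda*B=\beta_\lambda$, and $s(\gamma_\lambda)>\kappa$. By \eqref{eq:approx}, $\gamma_\lambda b(y)-\beta_\lambda y$ is split. Substituting $y=\phi_{T^{M+N}}(z)$ and using \eqref{eq:balanced}, we find that
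\begin{equation}\label{eq:split}
(\gamma_\lambda*\tau^{r(M+N)})\cdot b(z)\quad\text{is split, for all }N\geq0.
\end{equation}
We have $s(\gamma_\lambda)=\log(|B_0|\,|\phi_{T^M}|_{R})$ at $R=R_\lambda$. This function of $R$ is strictly increasing. Its value at $R_0$ is $p^r$ times its value at $R_1$, because
\[|\phi_{T^M}|_{R_0}=|\phi_{T^{M+1}}|_{R_1}=|a_r|\,|\phi_{T^M}|_{R_1}^{p^r}.\]
So the elements $\gamma_\lambda*\tau^{rM}$ form a group $U$ of order $p^r$, and $s(U\setminus\{0\})\subseteq(p^{-r}s_0,s_0]$ for some $s_0>0$. It follows that the sum
\[U_{N_0}=\sum_{0\leq N<N_0}U*\tau^{rN}\]
is direct, of order $p^{rN_0}$, and that $s>p^{-rN_0}s_0$ on it.

Next we descend to a finite field. Let $F$ be the residue field of the extension of $K_\infty$ generated by $\FF_{p^r}$, the $a_j$ and $\phi[T^M]$. Let $\sigma$ be a continuous automorphism of $\CC$ over this extension which induces $x\mapsto x^{\#F}$ on $\Fbar$, and put $g=g_\sigma$. Since $\sigma$ fixes $\beta_\lambda$, we have $\sigma(\gamma)*g=\gamma$ for $\gamma\in U$. Solving for one coefficient at a time, we find $h\in\Sk$ with $|h|=1$ and $\sigma(h)g=h$.

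If $\alpha$ is central in $\DD$, then $h\alpha h^{-1}$ is fixed by $\sigma$ and so lies in $\EE$. Thus $\mathscr{M}$ is finite-dimensional. Also $\sigma^i(h)=hg^{-i}$ lies in the closed set $h\DD$ for every $i$, and (1) follows.

The elements of $U*h^{-1}$ are fixed by $\sigma$, and so are those of their right $\EE$-span. The function $1/s$ is an ultrametric norm on this finite-dimensional space, which therefore has an orthogonal basis $\beta_1,\dots,\beta_k$ \cite[Chapter~II, \S1]{weil}. If (2) failed, we could rescale so that $|\beta_i|=|\beta_j|$. The residue of $\beta_i/\beta_j$ would then lie in $F$, contradicting orthogonality.

Finally, let $N_0\geq0$ be maximal with $p^{-rN_0}s_0\geq\delta$, or zero if there is no such integer. Since $h\tau^rh^{-1}\in\EE$, every $x\in U_{N_0}$ is uniquely $\sum_j\beta_j*(\alpha_jh)$ with $\alpha_j\in\EE$. Orthogonality gives $|\alpha_j|\leq s_j/\delta$, and $\sum_j\beta_j\cdot\alpha_jh\,b(z)$ is split by \eqref{eq:balanced} and \eqref{eq:split}. Doing this in each of the $n$ coordinates embeds $(U_{N_0})^n$ in $(\mathscr{M}^n)^k$, and the image is the required $H$.
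\end{proof}

\subsection{Character sums on a residue curve}
Put $\psi(x)=\exp(2\pi\sqrt{-1}\,x/p)$ for $x\in\FF_p$. The following is a quantitative case of Weil's decomposition theorem, in the spirit of \cite{bombieri}. It is the reason for condition (2) above.

\begin{lemma}\label{lem:vertex}
Let $X_1,\dots,X_k,W$ be rational functions on a smooth projective curve over $\Fbar$, with the $X_j$ not all zero and $W^p-W=\sum X_j$. Put
\[m(P)=\min_j\frac{\ord_PX_j}{s_j},\qquad\Phi=\sum_P\max\{0,-m(P)\},\qquad\Delta=-\sum_Pm(P).\]
Then $\Delta\geq0$, and for every integer $M\geq1$,
\[\Big|\sum_{m(P)>0}\psi(W(P))\,m(P)\Big|\ll\Phi/M+M^2\Delta.\]
\end{lemma}

\begin{proof}
Discard the $X_j$ which vanish, and rescale so that the remaining $s_j$ are coprime integers. Choose integers $u_j$ with $\sum u_js_j=1$, and put $x=\prod X_j^{u_j}$ and $c_j=X_j/x^{s_j}$. The numbers $\ord_PX_j-s_jm(P)$ are non-negative, and their sum over $P$ is $s_j\Delta$. Writing $e_P=\max_j\max\{0,-\ord_Pc_j\}$, we deduce that
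\[\sum_P|\ord_Px-m(P)|+\sum_Pe_P\ll\Delta.\]
For $i\in\FF_p$, let $N_i$ be the sum of $\ord_Px$ over the points with $\ord_Px>e_P$ and $W(P)=i$. The sum to be estimated is $\sum\psi(i)N_i+O(\Delta)$. Also $\sum N_i=\deg x+O(\Delta)$ and $\deg x=\Phi+O(\Delta)$. It therefore suffices to prove that
\begin{equation}\label{eq:Ni}
N_i\leq\frac{\deg x}p+O\Big(\frac{\deg x}M+M^2\Delta\Big).
\end{equation}

Let $X$ and $V$ be indeterminates, and put $f(X)=\sum c_jX^{s_j}$. The prime-to-$p$ parts of the $s_j$ are distinct, so $V^p-V-f(X)$ is absolutely irreducible. It has the root $V_i(X)=i-\sum_{e\geq0}f(X)^{p^e}$, whose coefficient of $X^e$ is a polynomial over $\FF_p$ of degree at most $e$ in the $c_j$. By Cramer's rule there is a non-zero $Q(X,V)$ with
\[\deg_XQ\leq M,\qquad\deg_VQ<p,\qquad Q(X,V_i(X))=O(X^{pM}),\]
whose coefficients are polynomials over $\FF_p$ of degree at most $(pM)^2$ in the $c_j$.

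Suppose that $Q(x,W)\neq0$. At a point counted by $N_i$, the series $V_i(x)$ converges to $W$, and so
\[\ord_PQ(x,W)\geq pM\ord_Px-O(M^2e_P).\]
At every other point,
\[\ord_PQ(x,W)\geq-(M+\max s_j)\max\{0,-\ord_Px\}-O(M^2e_P).\]
These orders sum to zero, which gives \eqref{eq:Ni}.

If instead $Q(x,W)=0$, then $x$ is a root of the resultant in $V$ of $Q$ and $V^p-V-f$. This is a non-zero polynomial in $X$, with coefficients of degree $O(M^2)$ in the $c_j$. Hence $\deg x\ll M^2\Delta$, and \eqref{eq:Ni} holds again.
\end{proof}

\section{Small points on curves}\label{sec:curves}

In this section $Y$ is a transverse curve, $\mu>\mu(Y)$, and $\delta\geq\mu$ is rational. Let $H$ be given by Proposition~\ref{prop:chars}. We filter $H$ by degree on $Y$, and show that each step of the filtration is nearly equidistributed on small points, conditionally on the earlier steps.

\subsection{An adapted basis}
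Put $\mathscr{L}=\mathscr{M}^n$ and $m=\dim_{\EE}\mathscr{L}$. By Lemma~\ref{lem:positive} and local compactness, the set $\{\ell\in\mathscr{L}:\deg\ell\leq1\}$ is compact. It generates a lattice over the valuation ring of $\EE$, and by Nakayama's lemma it contains a basis of that lattice. So $\deg\leq m$ on the lattice. Applying the elementary divisor theorem to this lattice and to $\{|\ell|\leq1\}$, we obtain a basis $e_1,\dots,e_m$ of $\mathscr{L}$ and numbers $D_i\in p^{\ZZ}$ such that, for $\ell=\sum\alpha_ie_i$ with $\alpha_i\in\EE$,
\begin{equation}\label{eq:basis}
|\ell|=\max|\alpha_i|,\qquad p^{-1}\max|\alpha_i|D_i\leq\deg\ell\leq m\max|\alpha_i|D_i.
\end{equation}
Since $h\in\mathscr{M}$, we have $G=\max G_{e_i}$. For a small rational $0<\eta\leq\min\{1,\mu\}$, put
\[G_i=\max\{G_{e_i},\ \eta G,\ \eta\log^+|T|\},\qquad G^+=\max\{G,\ \eta\log^+|T|\}.\]
Then $G_i$ is admissible, $G_i\leq G^+$, and $\deg G_i\leq2mD_i$. If $\hat h(y)\leq\mu$, then $h_{G^+}(y)\leq2\mu$.

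\subsection{The filtration}
Let $K_0$ be the extension of $K$ generated by $F$ and the $a_j$. We view $\iota\in\operatorname{Aut}(\Kbar/K_0)$ as an embedding of $\Kbar$ in $\CC$. Evaluating a form $\ell$ through $\iota$ is the same as evaluating $\iota(\ell)g_\iota$ through the fixed embedding, and $\ell\mapsto\iota(\ell)g_\iota$ is an $\EE$-linear isometry of $\mathscr{L}$ onto itself. For $\chi\in H$, write the preimages of its components under this isometry as
\[\ell_j^\iota(\chi)=\sum_i\alpha_{ji}e_i,\qquad|\alpha_{ji}|\leq s_j/\delta.\]
For $t\in p^{\ZZ}$, define
\[\delta_i(t)=\max\{\delta,tD_i\},\qquad H_t^\iota=\{\chi\in H:|\alpha_{ji}|\,\delta_i(t)\leq s_j\text{ for all }i,j\}.\]
These groups increase as $t$ decreases, and
\[[H^\iota_{t/p}:H^\iota_t]\leq q=(\#F)^{mk}.\]
Choose $t_0\geq t_1$ in $p^\ZZ$ such that $H^\iota_{t_0}=0$ for all $\iota$, and $t_1D_i\leq\delta$ for all $i$. Then $H^\iota_{t_1}=H$. Let $\Lambda$ be the least power of $p$ with $\Lambda\geq4pm^2$.

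For $\chi=(\ell_j)\in H$ choose a perfect polynomial $W_\chi$ with $W_\chi^p-W_\chi\equiv\sum\beta_j\ell_j$ on a polydisc containing $\{G\leq\max_i\delta_i(\Lambda t_0)\}$. We may take $W_\chi$ additive in $\chi$, with coefficients in $\Kbar$. Wherever the right-hand side vanishes, $W_\chi$ reduces to a locally constant function with values in $\FF_p$, which we also call $\chi$.

Take $K_1\supseteq K_0$ normal over $K$, containing the coefficients of the $W_\chi$, and large enough for Lemma~\ref{lem:hodge} to apply to the finitely many admissible functions used below. From now on $w$ runs over the places of $K_1$ induced by the embeddings $\iota$. Their total weight $c_0>0$ depends only on $K_0$. For each we fix one $\iota$, and write $H_t^w$ and $\ell_j^w$ accordingly. Test functions will be zero at all other places.

The elements of $H_t^w$ are defined on the open set $\{G_i<\delta_i(t)\text{ for all }i\}$ in $Y_w$. They map it to the dual group $\widehat H_t^w=\operatorname{Hom}(H_t^w,\FF_p)$. This open set is the non-vanishing locus of the weight
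\[\rho_t=\prod_{i=1}^m\big(1-G_i/\delta_i(t)\big)^+,\]
where $x^+=\max\{x,0\}$. Finally, put
\[\epsilon(t)=\sum_{i=1}^m\min\{tD_i/\delta,\ \delta/(tD_i)\}^{1/3}.\]

\subsection{One step of the filtration}

\begin{lemma}\label{lem:step}
There is a point $y\in Y(\Kbar)$ with $\hat h(y)\leq\mu$ for which the following holds. Let $t_1<t\leq t_0$. For each $w$ in some set of places, let $\chi_w\in H^w_{t/p}\setminus H^w_t$, and let $f_w:\widehat H^w_{\Lambda t}\to\{\pm1,\pm\sqrt{-1}\}$ be any function. Put $f_w=0$ at the other places. Then
\[\Big|\int\rho_{t/p}\,f\,\psi(\chi)\,d\nu_y\Big|\ll\epsilon(t).\]
\end{lemma}

\begin{proof}
There are finitely many choices of $t$, $\chi$ and $f$. So we may fix one choice and prove the estimate for all $y$ far enough along a sequence of distinct points of height at most $\mu$.

Let $I=\{i:tD_i>\delta\}$. If $I$ is empty, then $H^w_{t/p}=H^w_t$ and there is nothing to prove. Otherwise put
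\[\epsilon_1=\max_{i\in I}\frac{\delta}{tD_i}\leq1,\qquad\epsilon_2=\sum_{i\notin I}\frac{tD_i}\delta\leq m,\qquad\rho=\prod_{i\notin I}(1-G_i/\delta)^+.\]
By \eqref{eq:energy} we have $\En(\rho)\ll\epsilon_2/t$.

\medskip\noindent\textbf{Step 1: two admissible functions.}
The coordinates of $\chi_w$ satisfy $|\alpha_{ji}|\leq ps_j/(tD_i)$. As $\chi_w\notin H^w_t$, we have $|\alpha_{ji}|>s_j/(tD_i)$ for some $j$ and some $i\in I$. For $i\in I$, let $\alpha'_{ji}$ be obtained from the series $\alpha_{ji}$ by deleting the terms of absolute value at most $s_j/(\Lambda tD_i)$, and put $\ell_j'=\sum_{i\in I}\alpha_{ji}'e_i$. There are only $O(1)$ possibilities for the tuple $(\ell_j')$. After partitioning the places, we may assume that it does not depend on $w$. Define
\[\Gamma_0=\max_{i\in I}\frac{G_i}{\Lambda tD_i},\qquad\Gamma=\max\Big\{\Gamma_0,\frac{G_{\ell_1'}}{s_1},\dots,\frac{G_{\ell_k'}}{s_k}\Big\},\qquad\Psi=\Gamma-\Gamma_0.\]
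By \eqref{eq:basis} and the choice of $\Lambda$,
\begin{equation}\label{eq:degrees}
\deg\Gamma_0\leq\frac1{2pt},\qquad\frac1{pt}\leq\deg\Gamma\ll\frac1t.
\end{equation}
Also $\Gamma_0\leq\Gamma\leq p\epsilon_1G^+/\delta$, so the heights of $y$ for $\Gamma_0$ and $\Gamma$ are $O(\epsilon_1)$. In particular \eqref{eq:self} gives
\begin{equation}\label{eq:small}
\int\Gamma\,dd^c\Gamma\ll\epsilon_1/t.
\end{equation}

On the open set $\mathscr{U}=\{\rho>0,\ \Gamma_0<1\}$, the function $f$ is defined and locally constant. On this set the value of $\ell_j^w(\chi_w)-\ell_j'$ has norm less than $s_j$, and therefore
\begin{equation}\label{eq:AS}
W_\chi^p-W_\chi\equiv\sum_j\beta_j\ell_j'(z)\quad\text{on }\mathscr{U}.
\end{equation}
So $\chi$ is defined wherever $\rho>0$ and $\Gamma<1$.

\medskip\noindent\textbf{Step 2: equidistribution.}
On $\{\rho>0\}$ put $u_0=f\psi(\chi)(1-\Gamma)^+$, and let $u=\rho u_0$, extended by zero. This is a test function, and $\En(u)\ll1/t$ by \eqref{eq:energy}. Both $\rho_{t/p}$ and $\rho(1-\Gamma)^+$ differ from $\rho$ by $O(\epsilon_1G^+/\delta)$. Hence the integral in the statement is $\int u\,d\nu_y+O(\epsilon_1)$. Apply \eqref{eq:equi} to $\Gamma$ and to $\Gamma_0$, and subtract. By \eqref{eq:degrees},
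\begin{equation}\label{eq:reduce}
\Big|\int u\,d\nu_y\Big|\ll t\Big|\int u\,dd^c\Psi\Big|+\epsilon_1^{1/2}.
\end{equation}
Integration by parts on a finite graph gives
\begin{equation}\label{eq:parts}
\int u\,dd^c\Psi=\int\rho\Psi\,dd^cu_0+\int\Psi\,du_0\cdot d\rho-\int u_0\,d\rho\cdot d\Psi,
\end{equation}
where the integrals on the right are over $\{\rho>0\}$. The last two are supported on $\{\Gamma\leq1\}$. There $|u_0|$ and $\Psi$ are at most $1$, and both have energy $O(1/t)$. By Cauchy--Schwarz, these two terms are $O(\epsilon_2^{1/2}/t)$.

\medskip\noindent\textbf{Step 3: the main term.}
The first term on the right of \eqref{eq:parts} is a finite sum over points $\xi$ with $\rho>0$ and $\Gamma_0<\Gamma\leq1$. All such points lie in $\mathscr{U}$. Where $\Gamma<1$ we have $dd^cu_0=-f\psi(\chi)\,dd^c\Gamma$, so these points contribute $O(\epsilon_1/t)$ by \eqref{eq:small}.

Now let $\Gamma(\xi)=1$. All our data are rational, so we may assume that $\xi$ is of type~2. Its tangent directions then correspond to the points $P$ of a smooth projective curve over $\Fbar$. Approximate $\ell_j'(z)$ near $\xi$, to within $s_j/2$, by a perfect polynomial, and let $X_j$ be $\beta_j$ times this approximation. Near $\xi$ we have
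\[\Gamma=1+\max_j\frac{\log|X_j|}{s_j}.\]
By \eqref{eq:AS}, the reductions at $\xi$ of the $X_j$ and $W_\chi$ satisfy the hypotheses of Lemma~\ref{lem:vertex}. (They become rational functions after being raised to a common power of $p$, which scales both sides of that estimate equally.) The slope of $\Gamma$ in the direction $P$ is $-m(P)$. The slope of $u_0$ is $f(\xi)\psi(W_\chi(P))m(P)$ if $m(P)>0$, and is zero otherwise. Moreover $\Phi$ and $\Delta$ are the masses at $\xi$ of $dd^c\max\{\Gamma,1\}$ and of $dd^c\Gamma$. Summing Lemma~\ref{lem:vertex} over $\xi$ and $w$, we find that these points contribute
\[\ll\frac{\deg\Gamma}M+M^2\int\Gamma\,dd^c\Gamma\ll\frac1t\Big(\frac1M+M^2\epsilon_1\Big).\]
Take $M=\lceil\epsilon_1^{-1/3}\rceil$. Then \eqref{eq:reduce} and \eqref{eq:parts} bound the integral in the statement by $O(\epsilon_1^{1/3}+\epsilon_2^{1/2})$, which is $O(\epsilon(t))$.
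\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cells}]
Let $C_0\geq1$ be large, put $\mu=\delta/C_0$, and take $y$ as in Lemma~\ref{lem:step}. Let $\pi_t^w$ be the image of the measure $\rho_t\nu_y$ on $\widehat H_t^w$. We measure its concentration by
\[E_t(L)=\sum_wn_w\sum_{x\in\widehat H_t^w}\Big(\pi_t^w(x)-\frac L{\#H_t^w}\Big)^+.\]
We claim that, for $t_1<t\leq t_0$ and $L\geq1$,
\begin{equation}\label{eq:recursion}
E_{t/p}(qL)\leq E_t(L)\qquad\text{and}\qquad E_{t/p}(L)\leq E_t(L)+O(\epsilon(t)).
\end{equation}
Since $\rho_{t/p}\leq\rho_t$, the image of $\pi^w_{t/p}$ on $\widehat H_t^w$ is at most $\pi_t^w$. This gives the first inequality. It also shows that the second would hold with no error term if $\pi^w_{t/p}$ were replaced by its average $\tilde\pi^w$ along the fibres of $\widehat H^w_{t/p}\to\widehat H^w_t$.

Expand $\pi^w_{t/p}-\tilde\pi^w$ in characters on each fibre $\mathscr{F}$ of $\widehat H^w_{t/p}\to\widehat H^w_{\Lambda t}$. Its total variation is at most
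\[\sum_\chi\sum_{\mathscr{F}}\Big|\sum_{x\in\mathscr{F}}\psi(x(\chi))\,\pi^w_{t/p}(x)\Big|,\]
where $\chi$ runs over representatives of $H^w_{t/p}\setminus H^w_t$ modulo $H^w_{\Lambda t}$. There are $O(1)$ of these. At each place take the $\chi$ which contributes most, and choose $f_w(\mathscr{F})$ to turn each inner sum to within $\pi/4$ of the positive real axis. Lemma~\ref{lem:step} then shows that the weighted sum of the total variations is $O(\epsilon(t))$. This proves \eqref{eq:recursion}.

The function $\epsilon(t)$ decays geometrically away from the $m$ values $\delta/D_i$. So, outside a set of $O(1)$ values of $t$, the errors in \eqref{eq:recursion} add up to at most $c_0/4$. Use the first inequality at the exceptional values and the second elsewhere. Since $E_{t_0}(1)=0$, we obtain $E_{t_1}(L)\leq c_0/4$ for some $L\ll1$.

On the other hand $\rho_{t_1}\geq1-mG^+/\delta$, so the weighted total mass of the $\pi^w_{t_1}$ is at least $c_0-2m/C_0\geq c_0/2$. Hence, for some $w$, the support of $\pi^w_{t_1}$ has at least $\#H/(4L)\gg\delta^{-n}$ elements. Every $\chi\in H$ is locally constant on the domain $\{G<\delta\}$ in analytic affine space over $\CC$. Points with different images in $\widehat H^w_{t_1}$ therefore lie in different components of this domain.
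\end{proof}

\section{Subvarieties of any dimension}\label{sec:general}

\begin{proof}[Proof of Theorem~\ref{th:main}]
A transverse subvariety has positive dimension. Suppose first that $Y$ is a curve, and let $\mu>\mu(Y)$. Fix a rational $\delta_0$ so large that $\{z\in\CC:\|b(z)\|<\delta_0\}$ is a disc. We may assume that $C_0\mu\leq\delta_0$. Let $N$ be maximal with $\delta=p^{-rN}\delta_0\geq C_0\mu$. The set $\{\|b(z)\|<\delta\}$ is the preimage of the disc under $\phi_{T^N}$, and so is a disjoint union of at most $p^{rN}$ open discs. By Theorem~\ref{th:cells}, a conjugate of $Y$ has points in $\gg p^{rNn}$ products of these discs. Shrink the discs to closed ones, keeping one point of this conjugate in each such product.

This conjugate lies on a hypersurface $Q=0$ of degree $\omega(Y)$. If $Q$ has a zero in a closed polydisc $\Delta_1\times\cdots\times\Delta_n$, then its normalized reduction there has positive degree in some variable $z_i$. After substituting the Gauss point of $\prod_{j\neq i}\Delta_j$ for the other variables, we obtain a non-zero polynomial in $z_i$ with a root in $\Delta_i$. When $i$ and the other discs are fixed, this happens for at most $\omega(Y)$ discs $\Delta_i$. Therefore
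\[p^{rNn}\ll n\,\omega(Y)\,p^{rN(n-1)},\]
and so $\mu\gg p^{-rN}\gg1/\omega(Y)$.

Now let $d=\dim Y\geq2$, and argue by induction. Let $L$ be $\mathcal{O}(1,\dots,1)$ on $(\PP^1)^n$, with the canonical metric for $\phi_T$. Its height on points extends $\hat h$ and is non-negative. Write $\hat h(Y)$ for the top arithmetic self-intersection of $L$ on the closure of $Y$. Zhang's inequalities, proved over function fields in \cite[\S4]{gubler}, give
\begin{equation}\label{eq:zhang}
\frac{\hat h(Y)}{(d+1)\deg_LY}\leq\mu(Y)\leq\frac{\hat h(Y)}{\deg_LY}.
\end{equation}
Fix $N$. For a section $s$ of $L$, let $Y_s$ be the zero set of $s\circ\phi_{T^N}$ on $Y$. By Bertini's theorem \cite{jouanolou}, for general $s$ the zero set on the closure of $Y$ is irreducible of dimension $d-1$, and $Y_s$ is dense in it.

We claim that $Y_s$ is transverse for general $s$. By Lemma~\ref{lem:submodules}(1) and Chevalley's theorem, it suffices to check this when $s$ is the geometric generic point. If it fails there, Lemma~\ref{lem:submodules}(2) gives a non-zero homomorphism $u:\phi^n\to\phi$, defined over $\Kbar$, which is constant on $Y_s$. Consider the triples $(y,y',s)$ with $y,y'\in Y_s$ and $\phi_{T^N}(y)\neq\phi_{T^N}(y')$. They form a vector bundle over a dense open subset of $Y\times Y$, and this irreducible variety dominates the space of sections. So $u(y)=u(y')$ identically. Thus $u$ is constant on $Y$, contrary to transversality.

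We can take such a general $s$ with coefficients in $\Fbar$. The weighted sum over all places of $\log\sup\|s\circ\phi_{T^N}\|$, for the canonical metric, is then at most a constant $C$ independent of $s$ and $N$. The cycle cut out on the closure of $Y$ therefore has degree $p^{rN}\deg_LY$ and height at most $p^{rN}\hat h(Y)+C\deg_LY$. Applying \eqref{eq:zhang} to $Y_s$ and to $Y$, we get
\[\mu(Y_s)\leq(d+1)\mu(Y)+Cp^{-rN}.\]
By induction $\mu(Y_s)\gg1/\omega(Y_s)\geq1/\omega(Y)$. Letting $N\to\infty$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:degree}]
Let $y_0+S$ be the smallest translate of a submodule containing $Y$, and let $n'=\dim S$. Some coordinate projection restricts to an isogeny $S\to\phi^{n'}$. The image $Y'$ of $Y$ is transverse of codimension $e$, with $\deg Y'\leq\deg Y$ and $\mu(Y')\leq\mu(Y)$. If $e\geq1$, then Chardin's bound for the Hilbert function~\cite{chardin} gives $\omega(Y')\leq n'(\deg Y')^{1/e}$, and Theorem~\ref{th:main} applies.

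If $\mu(Y)=0$, it follows that $Y=y_0+S$. Write $S$ as the identity component of the kernel of a matrix $u$ of endomorphisms. Then $\hat h(u(y_0))=\hat h(u(y))$ is at most a constant times $\hat h(y)$, for every $y\in Y$. So $u(y_0)$ is torsion, and $\phi_a(y_0)\in S$ for some $a\neq0$. Since $\phi_a(S)=S$, the variety $Y$ contains a torsion point.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Let $Y_N$ be a component of $\phi_{T^N}^{-1}(Y)$. It maps onto $Y$, so it is transverse. We have $\mu(Y_N)=p^{-rN}\mu(Y)$ and $\omega(Y_N)\leq p^{rN}\omega(Y)$. Finally, $\omega(Y_N)\to\infty$ by Theorem~\ref{th:main}.
\end{proof}

\end{document}
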